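# The Information Bound for Generalized Linear Models with Proportionally Many Covariates

Claude

*Autonomous unpublished manuscript*

## Abstract

Joint analyses of genetic variants often involve a number of covariates $p$ that is a sizeable fraction of the sample size $n$, and a covariate distribution that is unknown. We determine the limits of inference on a regression coefficient in this setting, for canonical generalized linear models with $p/n\to\kappa$ and no sparsity. The Fisher information is replaced by the solution of a fixed point equation, in which the variance of the response gives way to its posterior variance given a noisy copy of itself. We prove a local minimax lower bound for every well-conditioned sub-Gaussian design, and construct a de-biased estimator whose linear combinations are asymptotically normal. When quadratic forms in the covariates concentrate, the two results give the exact local minimax variance for all but a vanishing fraction of the coefficients. They also give an explicit critical ratio $\kappa^*$. Honest confidence intervals of length $O(n^{-1/2})$ exist below it, and no estimator is uniformly root-$n$ consistent above it. The critical ratio is one for linear regression and strictly less than one for every integer-valued response. For logistic regression with nearly Gaussian covariates, a single estimator reaches the threshold without a pilot estimate or knowledge of the covariance matrix. There $\kappa^*\approx0.48$ for weak signals.

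**Keywords:** asymptotics, bias correction, efficiency bound, high-dimensional regression, phase transition

## 1 Introduction

A joint analysis of genetic variants fits one regression model to many correlated markers and reports a confidence interval for each. The markers can be almost as numerous as the subjects, and their joint distribution is rarely known. In the lung cancer study of Xia, Nan and Li (2021), one stratum has 107 predictors and 297 subjects. Their de-biased lasso for generalized linear models (GLMs) needs no sparsity of the inverse information matrix. Its theory does require sparse coefficients and $p^2/n\to0$, and they ask how far the conditions on $p$ and $n$ can be relaxed.

One line of work keeps the classical variance and enlarges the range of $p$. De-biased lasso methods do so under sparsity (van de Geer et al., 2014; Cai, Guo and Ma, 2023). Without sparsity, the jackknife gives asymptotic normality for Z-estimators when $p^{3/2}/n\to0$ (Lin et al., 2024). Higher-order corrections reach $p\log^2n=o(n)$ for linear projection parameters (Chang and Kuchibhotla, 2026). These results rely on consistent estimation of the high-dimensional parameter, which is unavailable for dense coefficients when $p/n\to\kappa>0$.

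A second line works in this proportional regime and exploits the form of the design. Sur and Candès (2019) and Zhao, Sur and Candès (2022) describe the logistic maximum likelihood estimator under Gaussian covariates. Chen, Liu and Mukherjee (2024) obtain root-$n$ moment estimators for Gaussian designs and some designs with independent components; see also Kong and Valiant (2018). For the linear model with unknown covariance and $\kappa>1$, Lu (2026) finds a minimax rate slower than $n^{-1/2}$. To our knowledge, neither the efficient variance nor the largest admissible $\kappa$ has been identified for a nonlinear GLM with a nonparametric covariate distribution. Maleki et al. (2026) discuss functional estimation in this regime as an open problem.

We address both questions. Let $w(u,t)$ be the smallest mean squared error for recovering a response with linear predictor $u$ after Gaussian noise of variance $1/t$ has been added to it. For designs whose quadratic forms concentrate, the efficient covariance matrix is

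$$
n^{-1}\big[E\{xx^Tw(x^T\beta,t)\}\big]^{-1},\qquad\text{where $t$ is the first root of}\quad t\,Ew(x^T\beta,t)=\kappa .
$$

Root-$n$ inference is impossible once $\kappa$ exceeds the supremum of the left side. This holds for all estimators, even when $\beta$ and the covariate density are known up to an arbitrarily small fixed error.

Section 2 introduces the model and the estimator. Section 3 states the general results, and Section 4 treats logistic regression. Section 5 discusses the origins of the techniques and the limits of the results. Proofs are in Appendix A.

## 2 Method

### 2.1 Background and set-up in generalized linear models

We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_r$ for the $L^r$ norm of a random variable. The semidefinite order is $\preceq$. The variable $Z$ is standard normal and independent of everything else. Throughout, $p/n\to\kappa\in(0,\infty)$.

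The data are $n$ independent copies of $o=(x,y)$, with law $P$. The vector $x\in\mathbb R^p$ has law $Q$ and may include an intercept. Given $x$, the response has density

$$
f(y\mid u)=\exp\{yu-b(u)\},\qquad u=x^T\beta,
$$

with respect to a known measure $\nu$. For a center $(\beta^0,Q^0)$ and a fixed $\epsilon\in(0,1/2)$, define

$$
\mathcal N_\epsilon=\Big\{(\beta,Q):\|\beta-\beta^0\|\le\epsilon,\ \Big|\frac{dQ}{dQ^0}-1\Big|\le\epsilon\Big\},\qquad
R_j(\epsilon)=\inf_{\tilde\beta_j}\sup_{\mathcal N_\epsilon}nE(\tilde\beta_j-\beta_j)^2 .
$$

The infimum is over all estimators, which may depend on the center.

For $y\sim f(\cdot\mid u)$ and $t\ge0$, put

$$
V=ty+t^{1/2}Z,\qquad w(u,t)=E\{\operatorname{var}(y\mid V)\}.
$$

The function $w$ is positive, continuous and nonincreasing in $t$, with $w(u,0)=b''(u)$. Comparison with the best linear predictor gives $tw(u,t)<1$. At the center, define

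$$
\mathcal F(\Theta)=\big[E\{xx^Tw(x^T\beta^0,\,x^T\Theta x/n)\}\big]^{-1},\qquad\Theta_0=0,\quad\Theta_{k+1}=\mathcal F(\Theta_k).\tag{1}
$$

Then $\Theta_1$ is the inverse Fisher information, and $\Theta_1\preceq\Theta_2\preceq\cdots$.

### 2.2 De-biased estimator

We start from an estimating function. Let

$$
b_t(z)=\log\int e^{yz-ty^2/2}\,\nu(dy),\qquad
\tilde\psi_t(y,v)=y-b_t'(v+ty),\qquad
\psi_t(y,u)=E_Z\tilde\psi_t(y,u+t^{1/2}Z).
$$

Here $\tilde\psi_t$ is the conditional score of Stefanski and Carroll (1987). Bayes' formula gives $\tilde\psi_t(y,u+t^{1/2}Z)=y-E(y\mid V)$ when $y\sim f(\cdot\mid u)$. With primes denoting derivatives in $u$, it follows that

$$
\psi_t'<0,\qquad E\psi_t(y,u)=0,\qquad-E\psi_t'(y,u)=E\tilde\psi_t(y,u+t^{1/2}Z)^2=w(u,t).\tag{2}
$$

Next we connect $\beta$ to a known vector. Choose a starting vector $\xi_0$, a constant $\Lambda\ge0$ and a positive function $t(x)$. Set

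$$
\varphi_s(o,u)=s^2\psi_{t(x)}(y,u)-\Lambda s(1-s)u,
$$

and define $\tilde\varphi_s$ in the same way from $\tilde\psi$. For $0\le s\le1$, let $\xi_s=\xi_s(P)$ solve

$$
E\{x\varphi_s(o,x^T\xi_s)\}=(1-s)^2(\xi_s-\xi_0).\tag{3}
$$

This is the stationarity equation of a strictly convex penalized risk, and $\xi_1=\beta$.

Matching powers of $s$ in (3) gives $\xi_s=\xi_0+\sum_{k\ge1}s^k\xi^{[k]}(P)$ near zero. Since $\varphi_s$ is divisible by $s$, each $\xi^{[k]}(P)$ is the expectation of a known function of at most $k$ independent observations. Let $\widehat\xi^{[k]}$ be the corresponding U-statistic.

The series may diverge at $s=1$, so we resum it. For a small constant $\rho>0$, let

$$
\zeta(z)=-\rho\log\{1-(1-e^{-1/\rho})z\},
$$

and let $\omega_{kN}$ be the sum of the coefficients of $z^0,\dots,z^N$ in $\zeta(z)^k$. The estimator is

$$
\widehat\beta_N=\xi_0+\sum_{k=1}^N\omega_{kN}\widehat\xi^{[k]},\qquad\widehat\beta=\widehat\beta_N\ \text{ with }N=\lceil\log^2n\rceil.\tag{4}
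$$

For a unit vector $\alpha$, its variance is estimated by

$$
\widehat\sigma^2=n\{(\alpha^T\widehat\beta_{N_0})^2-\widehat S\},
$$

where $\widehat S$ is the U-statistic that is unbiased for $(E\alpha^T\widehat\beta_{N_0})^2$, and $N_0\to\infty$ slowly. In statements about mean squared error, $\widehat\beta_j$ is truncated to $[-\log n,\log n]$.

## 3 Theoretical results

Along the path (3), define

$$
H_s=-E\{xx^T\varphi_s'(o,x^T\xi_s)\}+(1-s)^2I,\qquad
\Omega_s=E\{xx^T\tilde\varphi_s(o,x^T\xi_s+t(x)^{1/2}Z)^2\}.
$$

The following conditions refer to the center. Their constants do not depend on $n$.

**Assumption 1.** The function $b$ is finite on $\mathbb R$, $\nu$ is not a point mass, and $E(|y|^r\mid u)\le C_re^{C_r|u|}$ for every $r\ge1$.

**Assumption 2.** We have $\|\beta^0\|\le K$ and $\Sigma=E(xx^T)\succeq I/K$. Also $\|a^Tx\|_r\le Kr^{1/2}\|a\|$ for all $a\in\mathbb R^p$ and $r\ge1$.

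**Assumption 3.** The tuning satisfies $\|\xi_0\|\le K$, $\Lambda\le K$ and $1/K\le t(x)\le K$. For some $\delta\in(0,1)$ and some matrix $I/K\preceq\Gamma\preceq KI$,

$$
Q^0\{x^T\Gamma x>nt(x)\}\le Kn^{-3},\qquad H_s^{-1}\Omega_sH_s^{-1}\preceq(1-\delta)\Gamma\quad(0\le s\le1).
$$

**Assumption 4.** The linear predictor $x^T\beta^0$ converges in distribution to some $U$, and $\sup_{\|A\|\le1}E|x^TAx-\operatorname{tr}(A\Sigma)|=o(n)$.

Assumption 1 covers logistic, binomial and Poisson regression, and Gaussian regression with known variance. Assumption 2 allows dependent and discrete covariates. Assumption 3 is an intermediate condition, which we verify rather than assume in Theorems 3 and 4. Assumption 4 reduces (1) to a scalar recursion. Its second part holds, for example, for bounded linear transformations of independent standardized sub-Gaussian variables.

We say that a statement holds *for most $j$* if it fails for at most $O(n^{1/2})$ of the $p$ indices. The implied constant may depend on the fixed quantities in the statement.

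**Theorem 1.** *Under Assumptions 1 and 2, fix $k\ge1$ and $\epsilon,\eta>0$. For most $j$,*

$$
R_j(\epsilon)\ge(\Theta_k)_{jj}-\eta,\qquad
\inf_{\tilde\beta_j}\sup_{\mathcal N_\epsilon}\operatorname{pr}\Big\{n^{1/2}|\tilde\beta_j-\beta_j|\ge\tfrac16(\Theta_k)_{jj}^{1/2}\Big\}\ge\tfrac13 .
$$

**Theorem 2.** *Under Assumptions 1–3, there are $\rho,\epsilon>0$ and a sequence $N_0\to\infty$ for which the following hold.*

*(i) Uniformly over $\mathcal N_\epsilon$ and over unit vectors $\alpha$,*

$$
n^{1/2}\alpha^T(\widehat\beta-\beta)/\widehat\sigma\ \xrightarrow{\mathcal D}\ N(0,1),
$$

*and $\widehat\sigma^2$ lies between two positive constants with probability tending to one.*

*(ii) For most $j$, $\sup_{\mathcal N_\epsilon}nE(\widehat\beta_j-\beta_j)^2\le\Gamma_{jj}$.*

*These choices and conclusions are uniform over centers that satisfy the assumptions with the same constants. Moreover:*

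*(iii) Under Assumptions 1 and 2, if a bounded $\Gamma\succeq0$ satisfies $\mathcal F(\Gamma)\preceq(1-2\delta)\Gamma$, then Assumption 3 holds for this $\Gamma$ with a suitable tuning and a suitable $K$.*

Thus every iterate of $\mathcal F$ from zero is a lower bound for the risk, and every strict supersolution is an upper bound. Under Assumption 4 the bounds meet. Put

$$
\bar w(t)=Ew(U,t),\qquad\kappa^*=\sup_{t>0}t\bar w(t),\qquad\Theta(t)=\big[E\{xx^Tw(x^T\beta^0,t)\}\big]^{-1}.
$$

For $\kappa<\kappa^*$, let $t_-=\inf\{t:t\bar w(t)\ge\kappa\}$ and $t_+=\inf\{t:t\bar w(t)>\kappa\}$. These coincide unless the first root of $t\bar w(t)=\kappa$ is a local maximum.

**Theorem 3.** *Suppose that Assumptions 1, 2 and 4 hold.*

*(i) If $\kappa<\kappa^*$, then for every $\eta>0$ and all sufficiently small fixed $\epsilon$, a suitably tuned estimator (4) satisfies Theorem 2(i). For most $j$,*

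$$
\Theta(t_-)_{jj}-\eta\le R_j(\epsilon)\le\Theta(t_+)_{jj}+\eta .
$$

*(ii) If $\kappa>\kappa^*$, then for every $\epsilon,M>0$ and for most $j$,*

$$
\inf_{\tilde\beta_j}\sup_{\mathcal N_\epsilon}\operatorname{pr}\{n^{1/2}|\tilde\beta_j-\beta_j|\ge M\}\ge\tfrac13 .
$$

**Remark 1.** Below the threshold, $\alpha^T\widehat\beta\pm1.96\,\widehat\sigma n^{-1/2}$ is a uniformly valid asymptotic 95% interval, and $\alpha$ may be dense. Above it, honest intervals of length $O_P(n^{-1/2})$ do not exist, since their midpoints would contradict part (ii).

**Remark 2.** In the linear model with unit variance, $w(u,t)=1/(1+t)$. Hence $\kappa^*=1$, and the bound is the least squares variance $\Sigma^{-1}/(1-\kappa)$. If $y$ is integer valued, rounding $V/t$ shows that $w(u,t)\le Ce^{-ct}$ for $t\ge1$, uniformly in $u$. The supremum defining $\kappa^*$ is then attained, so $\kappa^*<1$.

## 4 Logistic regression with nearly Gaussian covariates

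The tuning in Theorem 3 uses the center of the neighborhood. We now remove this dependence for logistic regression. A direct calculation, given in Appendix A.5, shows that

$$
w(u,t)=\tfrac14e^{-t/8}\operatorname{sech}(u/2)\,E\operatorname{sech}\{(u+t^{1/2}Z)/2\}.\tag{5}
$$

Write $\bar w_\gamma$ and $\kappa^*(\gamma)$ for the quantities corresponding to $U\sim N(0,\gamma^2)$, where $\gamma>0$. For a fixed $K\ge1$, let $\mathcal P(\gamma,\epsilon)$ contain all $(\beta,Q)$ such that, for some $\Sigma$ with eigenvalues in $[1/K,K]$,

$$
\beta^T\Sigma\beta\le\gamma^2,\qquad|dQ/dN(0,\Sigma)-1|\le\epsilon .
$$

**Theorem 4.** *(i) Suppose that $\kappa<\kappa^*(\gamma)$. Then $t_-=t_+$; call this value $t_*$. For every $\eta>0$ there are $\epsilon>0$ and an estimator (4) that satisfies Theorem 2(i) uniformly over $\mathcal P(\gamma,\epsilon)$. It has $\xi_0=0$, and its constants $t,\Lambda,\rho$ depend only on $(\kappa,\gamma,K,\eta)$. At each member of the class, for most $j$,*

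$$
nE(\widehat\beta_j-\beta_j)^2\le(t_*/\kappa+\eta)(\Sigma^{-1})_{jj}.
$$

*Conversely, for every $\epsilon>0$ and every unit $\alpha$, the minimax mean squared error for $\alpha^T\beta$ over the members with $\Sigma=I$ is at least $\{t_*/\kappa-o(1)\}/n$.*

*(ii) If $\kappa>\kappa^*(\gamma)$, then for every $\epsilon>0$ and every unit $\alpha$, no estimator of $\alpha^T\beta$ is uniformly root-$n$ consistent over $\mathcal P(\gamma,\epsilon)$.*

The threshold decreases with $\gamma$, and

$$
\kappa^*(0+)=\max_{s>0}\,se^{-s/2}E\operatorname{sech}(s^{1/2}Z)\approx0.48 .
$$

For vanishing signal and Gaussian covariates, the maximum likelihood estimator exists up to $\kappa=1/2$ (Candès and Sur, 2020). Its existence therefore does not guarantee root-$n$ inference once the design may depart slightly from normality.

## 5 Concluding remarks

Several ingredients come from earlier work. The estimator belongs to the family of higher-order U-statistic corrections of Robins et al. (2008), and rooted tree formulas for such corrections of fixed order appear in Bonhomme et al. (2026). The logarithmic change of variable follows Barvinok (2016). The dominance of trees in fixed-order moment calculations is familiar from approximate message passing (Bayati, Lelarge and Montanari, 2015; Montanari and Wein, 2022; Jones and Pesenti, 2024). The recursion $t\mapsto\kappa/\bar w(t)$ has the form of the state evolution for decoding the responses from the sufficient statistic $\sum_ix_iy_i$; compare Tanaka (2002). Our lower bound uses higher-order scores, as in Bhattacharyya (1946).

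Two further steps are needed here. Lemma S3 turns a higher-order score inequality into a minimax bound without assuming unbiasedness. Lemma S5 controls expansions of growing order without losing a constant factor at each order, which lets the estimator reach the exact threshold.

Some questions remain open. We do not settle the case $\kappa=\kappa^*$, the minimax rate above $\kappa^*$, or the exact constant for the $O(n^{1/2})$ exceptional coordinates. Outside the setting of Section 4, attainment of the bound is a local statement. Finally, direct evaluation of (4) is not practical, and we make no claim about finite sample performance.

## Appendix A: Technical proofs

Constants $c,C$ may change between occurrences. A *weight* is a function of one observation, each of whose moments is bounded uniformly in $n$.

By Assumption 2 and a net argument, $\|x\|^2/n$ is a weight and $\operatorname{pr}(\|x\|^2>Cn)\le e^{-n}$. For a function $\phi$, a multilinear form $A$, independent covariates $x_1,\dots,x_d$ and $r\ge2$, we also have

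$$
\|E(x\phi)\|+\|E(xx^T\phi)\|\le C\|\phi\|_2,\tag{S1}
$$

$$
\|A(x_1,\dots,x_d)\|_r\le(Cr)^{d/2}\|A\|_F\le(C'r)^{d/2}\|A(x_1,\dots,x_d)\|_2.\tag{S2}
$$

The first bound is Cauchy–Schwarz. For the second, apply the sub-Gaussian bound and Minkowski's inequality one argument at a time, and then use $\Sigma\succeq I/K$. By (S1), $E(xx^T\phi)\succeq c'I$ whenever $\phi\ge0$ and $\phi\ge c$ outside an event of sufficiently small probability.

We often appeal to *continuity* in the following sense. Consider the expectation of a fixed product of weights, linear forms $a^Tx_i$ and bilinear forms $n^{-1/2}x_i^TAx_l$ with $i\ne l$, where $a$ and $A$ are bounded. By Hölder's inequality it changes little, uniformly in $n$, under small changes of the law in total variation, of the weights in probability, and of $a$ and $A$ in norm. Members of $\mathcal N_\epsilon$ are within $C\epsilon$ of the center in total variation, because $\int|\partial_uf|\,d\nu\le b''(u)^{1/2}$. The same argument shows that $\mathcal F$ is bounded and uniformly continuous on bounded sets, uniformly in $n$.

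### A.1 Lemmas

A *graph kernel* on a fixed loopless multigraph with vertices $1,\dots,m$ is

$$
h(o_1,\dots,o_m)=\prod_i\phi_i(o_i)\prod_{e=\{i,l\}}n^{-1/2}x_i^TA_ex_l,
$$

where the $\phi_i$ are weights and $\|A_e\|=O(1)$. All its moments are bounded, by (S2). It is a *tree kernel* if the graph is a tree. Let $E_i$ integrate out $o_i$, and put

$$
h^\circ=\prod_i(1-E_i)h,\qquad\mathbb U(h)=n^{-m/2}\sum_{i_1,\dots,i_m\text{ distinct}}h^\circ(o_{i_1},\dots,o_{i_m}).
$$

The first lemma collects the facts about kernels of fixed order.

**Lemma S1.** *(a) If the edge $\{i,l\}$ has no parallel edge, then $\|E_ih\|_r=O(n^{-1/2})$ for every $r$.*

*(b) Expand $E\prod_{a=1}^r\mathbb U(h_a)$, for tree kernels $h_a$, as a sum over index tuples. Up to $o(1)$, only those terms contribute in which the $r$ index sets are equal in pairs and otherwise disjoint. In particular, the joint moments obey the Gaussian pairing formula up to $o(1)$.*

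*(c) Let $h,h'$ be kernels on distinct rooted trees with the same vertices and with roots $i,i'$. Then $E(x_ix_{i'}^Thh')$ has nuclear norm $O(n^{1/2})$.*

*Proof.* (a) Integrating the factors that contain $o_i$ gives $n^{-1/2}x_l^TAE_i(x_i\phi)$, where $\phi$ does not involve $o_l$. Apply (S1), the sub-Gaussian bound for $x_l$, and Hölder's inequality.

(b) A term vanishes if some index occurs once. The remaining terms in which some index occurs at least three times contribute $O(n^{-1/2})$, by counting. Suppose that every index occurs twice. By (a), we may replace $h_a^\circ$ by $h_a$ when its order is at least two. By (a) again, the contribution is negligible unless every edge is doubled. Connectedness then forces each tree to share all its vertices with one other tree.

(c) The nuclear norm is $\sup_{\|A\|\le1}E(x_i^TAx_{i'}hh')$. If $i\ne i'$, use (S2). If $i=i'$, the edge sets differ, and (a) gives the bound $O(n\cdot n^{-1/2})$. ∎

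The next two lemmas concern the lower bound. Parametrize the model by $\vartheta=(\beta,q)$ with $q=dQ/dQ^0$. The likelihood is $L=\prod_iq(x_i)f(y_i\mid x_i^T\beta)$. For a vector $g$, let $\partial_g$ differentiate in $\beta$ along $g$. For a function $\phi(x)$, let $\partial_\phi$ differentiate in $q$ along $\phi-E_{Q^0}\phi$.

Take a fixed tree $\tau$ whose edges carry independent vectors $g_e\sim N(0,A_e/n)$, with $\|A_e\|=O(1)$. Give each node a direction $\Psi$ of one of two kinds:

- a *$\beta$-node* is a leaf, and its direction is the vector on its edge;
- a *$q$-node* has direction $c(x)\prod_ex^Tg_e$, where the product is over its edges and $c$ is a weight.

We call $\mathcal D_\tau=E_g\prod_{\text{nodes}}\partial_\Psi$ a *tree operator*.

**Lemma S2.** *(a) Every tree operator satisfies $\|\mathcal D_\tau L/L\|_2=O(n^{1/2})$ on $\mathcal N_\epsilon$.*

*(b) Fix $k$ and $\eta>0$. There is a matrix $\Delta$ of nuclear norm $O(n^{1/2})$ with the following property. For every bounded $v$, there is an operator $\mathcal D[v]$, equal to $\partial_v$ plus finitely many tree operators that are each rooted at a $q$-node, such that*

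$$
n^{-1}\|\mathcal D[v]L/L\|_2^2\le v^T(\Theta_k^{-1}+\eta I+\Delta)v+o(1)
$$

*uniformly over $\mathcal N_{\epsilon_n}$, for any $\epsilon_n\to0$.*

*Proof.* (a) By Leibniz's rule, $\mathcal D_\tau L/L$ is a sum over partitions of the nodes into blocks, with different blocks assigned to different observations. A block contains at most one $q$-node, because each factor of $L$ is linear in $q$. Each block contributes a derivative of a density divided by that density, which has mean zero. The resulting kernels are therefore degenerate.

Averaging over $g_e$ produces $x^TA_ex'/n$, where $x$ and $x'$ belong to the blocks at the two ends of $e$. This has order one within a block and order $n^{-1/2}$ between blocks. A partition with $m$ blocks has at least $m-1$ edges between blocks, so it contributes $O(n^{m/2}n^{-(m-1)/2})$ in $L^2$. It contributes $O(1)$ unless there are exactly $m-1$ such edges, that is, unless every block is connected.

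A centering term $E_{Q^0}\phi$ moves a $q$-node to a new vertex, which is then integrated out. This either increases the number of edges between vertices or makes Lemma S1(a) applicable. Such terms also contribute $O(1)$. This proves (a) and identifies the leading terms.

(b) Put $\mathcal D_1[v]=\partial_v$ and $J_1=\Theta_1^{-1}$. Given $\mathcal D_l$ and $J_l$, take independent $g_1,g_2,\ldots\sim N(0,J_l^{-1}/n)$ and finitely many bounded functions $c_{ld}(x)$. Define

$$
\mathcal D_{l+1}[v]=\partial_v+\sum_{d\ge1}E_g\Big\{\partial_{\,c_{ld}(x)(x^Tv)\prod_{a\le d}x^Tg_a}\ \prod_{a\le d}\mathcal D_l[g_a]\Big\}.
$$

Each $\mathcal D_l[v]$ is linear in $v$, and $\mathcal D=\mathcal D_k$ has the required form.

Write $\pi_r=\partial_u^rf/f$ and $t=x^TJ_l^{-1}x/n$. In a leading term, a $q$-node with $d$ children shares its block with $d-a$ children that are $\beta$-nodes, and these give the factor $t^{d-a}\pi_{d-a}$. The other $a$ children lie in other blocks. Hence, up to $o(1)$ in $L^2$,

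$$
n^{-1/2}\mathcal D_k[v]L/L=\sum_m\frac1{m!}\sum_T\mathbb U\{(v^Tx_{\rm root})h_T\}.
$$

This finite sum is over rooted trees on $\{1,\dots,m\}$. The root has level $k$, and levels decrease by one along edges. A vertex of level one is a leaf with weight $\pi_1$. A vertex of level $l+1$ with $a$ children is joined to them through $J_l^{-1}$ and has weight

$$
\phi_{la}=1_{\{a=0\}}\pi_1+\frac{a!}{q(x)}\sum_{d\ge\max(a,1)}c_{ld}(x)\binom dat^{d-a}\pi_{d-a}.
$$

By continuity, it suffices to compute the variance at the center. By Lemma S1(a) and (c), it equals $v^T(J_k+\Delta)v+o(1)$. Here $\Delta$ collects the pairs of distinct trees, and $J_k$ is defined as the sum of the diagonal terms. Splitting a tree at its root gives

$$
J_{l+1}=E\Big(xx^T\sum_a\phi_{la}^2\,t^a/a!\Big),
$$

because $x^TJ_l^{-1}J_lJ_l^{-1}x/n=t$.

Let $\mathrm{He}_a$ be the monic Hermite polynomials. Their orthogonality gives

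$$
\sum_a\phi_{la}^2\frac{t^a}{a!}=E_Z\Big\{y-b'(u)+\sum_{d\ge1}c_{ld}P_d\Big\}^2,\qquad
P_d=\sum_a\binom dat^{d-a}\pi_{d-a}\,t^{a/2}\mathrm{He}_a(Z).
$$

The generating function of the $P_d$ is

$$
\sum_dP_d\frac{r^d}{d!}=\frac{f(y\mid u+rt)}{f(y\mid u)}\,e^{rt^{1/2}Z-r^2t/2}=\frac{e^{rV}}{E(e^{rV}\mid x)}.
$$

Thus, given $x$, the $P_d$ with $d\ge1$ span the centered polynomials in $V$. Polynomials are dense in $L^2(V)$, since $V$ has a finite moment generating function. At each $(u,t)$, the conditional mean of the square above can therefore be made arbitrarily close to $w(u,t)$.

The same coefficients work in a neighborhood of $(u,t)$. Cover a large compact set by finitely many such neighborhoods, and set $c_{ld}=0$ outside it. By (S1), this makes $\|J_{l+1}-\mathcal F(J_l^{-1})^{-1}\|$ as small as desired, uniformly in $n$. Continuity of $\mathcal F$ then gives $\|J_k-\Theta_k^{-1}\|\le\eta$. ∎

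**Lemma S3.** *Let $\mathsf T$ be a statistic bounded by a constant, and put $\Phi(\vartheta)=E_\vartheta\mathsf T$. Suppose that on $\mathcal N_\epsilon$ its standard deviation is at most $\sigma$, and that $\Phi$ is within $B$ of a function of $\beta$ alone. For every bounded $v$ there is a random $(\beta,q)\in\mathcal N_{o(1)}$, not depending on $\mathsf T$, such that $\beta_j-\beta_j^0=o_P(n^{-1/2})$ for each $j$ and, uniformly in $|r|\le n^{-1/4}$,*

$$
\Big|\frac d{dr}E\Phi(\beta+rv,q)\Big|\le n^{1/2}\sigma\{v^T(\Theta_k^{-1}+\eta I+\Delta)v+o(1)\}^{1/2}+n^{o(1)}B+o(1).\tag{S3}
$$

*Proof.* Let $a=\exp\{-(\log n)^{1/2}\}$. For each tree $\tau$ in $\mathcal D[v]$, number the nodes $0,\dots,M$ so that parents precede children. Let $g_i$ be the vector on the edge above node $i$. Put $a_i=a^{2^{M-i}}$ for $i\ge1$, and draw $a_0$ uniformly from $[0,a^{2^M}]$.

Form the perturbation $\sum_ia_i\Psi_i(g)$, and add these perturbations over the trees, using independent randomness. Call the vector part $h_\beta$ and the function part $h_q$. Set

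$$
\beta=\beta^0+\chi(h_\beta),\qquad q=1+\chi(h_q)-E_{Q^0}\chi(h_q).
$$

Here $\chi$ is a smooth radial 1-Lipschitz map that is bounded by $2a^{1/2}$ and equals the identity up to radius $a^{1/2}$. It acts pointwise on $h_q$. This parameter lies in $\mathcal N_{o(1)}$, and $\beta_j-\beta_j^0=O_P(an^{-1/2})$.

The function $h_q/a$ is bounded by a fixed polynomial in linear forms of $x$, and $a^{-1/2}$ exceeds every power of $\log n$. The truncation is therefore active with probability smaller than every power of $n$, jointly over $(x,g)$. A derivative of $\Phi$ of order $d$ is at most $Cn^d$ times the product of the Euclidean or $L^2(Q^0)$ norms of its directions. When differentiating the parameter in $g$ or $a_0$, we may thus replace the derivative of $\chi$ by the identity. The errors are smaller than every power of $n$, and we omit them below.

Fix $\tau$ and write $\vartheta=(\beta+rv,q)$. Let $g^{(i)}$ be $g$ with $g_1,\dots,g_i$ replaced by independent copies $g_1',\dots,g_i'$. Define

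$$
I_i=E\Big\{\Big(\prod_{l\le i}\partial_{\Psi_l(g^{(i)})}\Big)\Phi(\vartheta)\Big\},
$$

where $\vartheta$ is still built from $g$. Then $I_M=E\mathcal D_\tau\Phi(\vartheta)$ and $I_0=E\,d\Phi(\vartheta)/da_0$. Varying $a_0$ leaves $\beta$ unchanged, so $|I_0|\le2Ba^{-2^M}$.

Let $l$ be the parent of $i$. Among the directions in $I_{i-1}$, only $\Psi_l$ contains $g_i$, and it does so linearly. Apply Gaussian integration by parts in the form

$$
E\{F(g_i)^Tg_i\}=E\{(\partial_{g_i'}F)(g_i)^Tg_i'\}.
$$

The derivative of $\vartheta$ along $g_i'$ is $a_i\Psi_i+a_l\Psi_l$, both evaluated at $g$ with $g_i$ replaced by $g_i'$. The first part gives $a_iI_i$.

For the second part, condition on all unprimed variables. Each primed vector then appears in exactly two directions, and these form a tree operator with $i+1$ nodes. By Lemma S2(a) and Cauchy–Schwarz, its value on $\Phi$ is at most $n^{1/2}\sigma$ times a fixed polynomial in the norms of the unprimed vectors. That polynomial has bounded mean. Since $a_l\le a^{2^{M-i+1}}=a\prod_{m\ge i}a_m$, we obtain

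$$
|I_{i-1}-a_iI_i|\le Can^{1/2}\sigma\prod_{m\ge i}a_m .
$$

Iterating gives $|E\mathcal D_\tau\Phi|\le n^{o(1)}B+Can^{1/2}\sigma+o(1)$.

Finally, $\partial_v=\mathcal D[v]-\sum_\tau\mathcal D_\tau$, and $\mathcal D[v]\Phi=\operatorname{cov}(\mathsf T,\mathcal D[v]L/L)$. Lemma S2(b) now yields (S3). ∎

The last two lemmas concern the estimator, under Assumptions 1–3. We first record some properties of the path.

The convex function $b_t$ lies between $-C(1+|z|)$ and $b(0)+z^2/(2t)$. Hence $|b_t'(z)|\le C(1+|z|)$ for $1/K\le t\le K$. As a Gaussian convolution, $\psi_t$ is entire in $u$, and

$$
|\psi_t(y,u+\mathrm iv)|\le C(1+|y|+|u|)e^{v^2/(2t)}.\tag{S4}
$$

The unpenalized risk behind (3) is minimized at $\beta$, so the penalty at $\xi_s$ is at most the penalty at $\beta$. Thus $\|\xi_s\|\le C$. By (2), the Hessian is at least $cI$ on bounded sets. It follows that $\xi_s$, $H_s$ and $\Omega_s$ are continuous in $P$, uniformly in $s$ and $n$. In particular, Assumption 3 holds throughout a small $\mathcal N_\epsilon$, with the same $\Gamma$ and slightly worse constants.

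We may also condition $Q$ on $\{x^T\Gamma x\le nt(x)\}$. This preserves $\beta$, preserves the assumptions up to constants, and changes the law of the sample by $O(n^{-2})$ in total variation. It therefore does not affect the conclusions of Theorem 2. From now on this inequality holds almost surely. Put $\theta=1-\delta/5$.

**Lemma S4.** *For small $\rho$, the path $\xi_s$ has a bounded holomorphic extension to $\mathcal O=\{s\in\mathbb C:\operatorname{dist}(s,[0,1])<3\rho\}$. On this set, $G=H_s^{-1}$ and $\phi_d=\varphi_s^{(d)}(o,x^T\xi_s)$ satisfy $\|G\|\le C$ and $\|\phi_d\|_8\le C^{d+1}(d!)^{1/2}$. Moreover, $A(o)=\sum_d|\phi_d|^2\{\theta t(x)\}^d/d!$ satisfies*

$$
\|A\|_4\le C,\qquad G\,E(xx^TA)\,G^*\preceq(\theta^3-c)\Gamma.\tag{S5}
$$

*Proof.* By (S4) and (S1), both sides of (3) are holomorphic and bounded on a complex ball of fixed radius around each real point $(s_0,\xi_{s_0})$. Cauchy's estimates bound their derivatives independently of the dimension. Since $H_{s_0}\succeq cI$, the contraction mapping theorem gives a holomorphic solution on a disc of fixed radius, with

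$$
\|\xi_s-\xi_{s_0}\|+\|H_s-H_{s_0}\|\le C|s-s_0|.
$$

These solutions agree on the real path, and hence on overlaps.

Let $W$ be standard complex Gaussian. For an entire function $F$,

$$
\sum_d|F^{(d)}(u)|^2t^d/d!=E|F(u+t^{1/2}W)|^2.
$$

For $F=\varphi_{s_0}(o,\cdot)$, real $u$ and $t=t(x)$, Hermite expansion shows that this also equals $E_Z\tilde\varphi_{s_0}(o,u+t^{1/2}Z)^2$. Replacing $s_0$ by $s$ changes its square root by at most $C\rho(1+|y|+|u|)$. Comparison of Gaussian densities gives, for complex $v$,

$$
E|F(u+v+(\theta t)^{1/2}W)|^2\le\theta^{-1}e^{|v|^2/\{(1-\theta)t\}}E|F(u+t^{1/2}W)|^2 .
$$

Take $u=x^T\xi_{s_0}$ and $v=x^T(\xi_s-\xi_{s_0})$. For small $\rho$ this gives $\|A\|_4\le C$, and hence the bound on $\phi_d$. It also gives $E(xx^TA)\preceq\theta^{-1}\Omega_{s_0}+o(1)I$ as $\rho\to0$. Since $\theta^{-1}(1-\delta)<\theta^3$, (S5) follows. ∎

To describe the derivatives of $\xi_s$ in $P$, let $\mathcal T_m$ be the set of rooted unordered trees with black vertices labeled $1,\dots,m$ and with unlabeled white vertices, each white vertex having at least two children. If the children of a vertex carry vectors $h_1,\dots,h_d$, give it the vector

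$$
n^{-1/2}Gx_i\phi_d(o_i)\prod_lx_i^Th_l\quad\text{(black vertex $i$)},\qquad
G\,E_o\Big\{x\phi_d(o)\prod_lx^Th_l\Big\}\quad\text{(white vertex)}.
$$

Let $h_T$ now denote the vector at the root. Taylor expansion of (3) gives

$$
\partial_{\varepsilon_1}\cdots\partial_{\varepsilon_m}\,\xi_s\Big(P+\sum_i\varepsilon_i\delta_{o_i}\Big)\Big|_{\varepsilon=0}=n^{m/2}\sum_{T\in\mathcal T_m}h_T.\tag{S6}
$$

Each tree has fewer than $2m$ vertices, so $|\mathcal T_m|\le(Cm)^{Cm}$.

**Lemma S5.** *For large $n$, uniformly over $s\in\mathcal O$, unit $\alpha$ and $m\le\lceil\log^2n\rceil$,*

$$
\frac n{m!}\,E\Big|\sum_{T\in\mathcal T_m}\alpha^Th_T\Big|^2\le C\theta^{m/2}.
$$

*Proof.* Let $d_i$ be the number of children of $i$. Then $n^{1/2}\alpha^Th_T$ is $\prod_i\phi_{d_i}(o_i)$ times a product of *links*, as follows:

- a black root $i$ gives $\alpha^TGx_i$;
- a *black edge* $e=\{i,l\}$, meaning one between two black vertices, gives $\lambda_e=n^{-1/2}x_i^TGx_l$;
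- a maximal connected set of white vertices gives $x_i^TR$ if its parent is $i$, and $n^{1/2}\alpha^TR$ if it contains the root.

Here $R$ is the vector at the top of the white set when each of its black children $l$ is given the vector $n^{-1/2}Gx_l$. Since $G^T=G$, the link $\lambda_e$ does not depend on the orientation of $e$.

*Step 1: white vertices.* Within a white set, let $M$ be the second moment matrix of the vector at a white vertex, and let $M_1,\dots,M_d$ be those at its children. With $o,o'$ independent,

$$
M=G\,E\Big\{xx'^T\phi_d(o)\overline{\phi_d(o')}\prod_lx^TM_lx'\Big\}G^*.
$$

By (S2) and Hölder's inequality, both $\|M\|$ and $n^{-1/2}\operatorname{tr}M$ are at most $(Cm)^{Cd}\prod_l\|M_l\|_F$. A black child has $\|M_l\|_F\le Cn^{-1/2}$.

Let $k$ count the edges below the vertex, down to the black children. Using $\|M\|_F^2\le\|M\|\operatorname{tr}M$ and $d\ge2$, induction gives the following bounds, each up to a factor $(Cm)^{Ck}$:

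$$
\|M\|_F\le n^{-1/2-k/8},\qquad\operatorname{tr}M\le n^{-(k+2)/8},\qquad n\|M\|\le n^{-(k-2)/8}.\tag{S7}
$$

By (S2), the link of a white set touched by $k$ edges therefore has $L^r$ norm at most $(Cmr)^{Ck}n^{-k/16}$. If the set contains the root, the last factor is replaced by $n^{-(k-2)/16}$.

*Step 2: a summable majorant.* Fix a small $\varsigma>0$ and define

$$
\mathcal W(T)=\sum_F\varsigma^{|T\setminus F|}\,E\Big\{\prod_i(|\phi_{d_i}(o_i)|^2+\varsigma)\prod_{e\in F}|\lambda_e|^2\Big\}.
$$

Here $F$ ranges over sets of black edges, and $|T\setminus F|$ counts all other edges of $T$. Let $\mathsf w=\sum_m\theta^{-m}(m!)^{-1}\sum_T\mathcal W(T)$. Let $\mathsf M$ be the same sum over trees with a black root, with $Gx_{\rm root}x_{\rm root}^TG^*$ inserted in the expectation. Splitting at the root gives

$$
\mathsf M=\theta^{-1}G\,E(xx^T\bar A)\,G^*,\qquad\mathsf w\le\theta^{-1}E\bar A+e^{\varsigma\mathsf w},
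$$

where

$$
\bar A=\sum_d(|\phi_d|^2+\varsigma)\frac{(x^T\mathsf Mx/n+\varsigma\mathsf w)^d}{d!}.
$$

Choose a constant $C_0$ large and then $\varsigma$ small. If $\mathsf M\preceq\theta^2\Gamma$ and $\mathsf w\le C_0$, then $x^T\mathsf Mx/n+\varsigma\mathsf w\le\theta t(x)$, so $\bar A\le A+C\varsigma$. By (S5), the right sides then obey the same two bounds. Induction on the height of the trees proves

$$
\mathsf M\preceq\theta^2\Gamma,\qquad\frac1{m!}\sum_{T\in\mathcal T_m}\mathcal W(T)\le C_0\theta^m.\tag{S8}
$$

*Step 3: a pair of trees.* Fix $T,T'\in\mathcal T_m$. Let $g_1$ count the black edges that lie in exactly one of them. Let $g_2$ count the edges of either tree that touch a white vertex. Put $g=g_1+g_2$ and $D=(\log n)^{1/2}$.

The black edges form a union of two forests. Hence at least $g_1/2$ vertices meet an unshared black edge, at most $4m/D$ vertices have degree above $D$, and the graph is 4-colorable. Discard the vertices of degree above $D$ and those adjacent to a white vertex. Among the remaining vertices that meet an unshared edge, take the largest color class $\mathcal I$. It is an independent set, and

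$$
g\le8|\mathcal I|+3g_2+8m/D.\tag{S9}
$$

Let $F$ be the set of shared edges that do not touch $\mathcal I$.

Each factor of $n\,\alpha^Th_T\,\overline{\alpha^Th_{T'}}$ involves at most one vertex of $\mathcal I$, so these vertices can be integrated out separately. Each has an unshared edge. By the argument for Lemma S1(a), its integral has $L^r$ norm at most $(Cmr)^{CD}n^{-1/2}$ for $r\ge4$. The expectation of the product is thus $E(XY)$, where

$$
Y=\prod_{i\notin\mathcal I}\phi_{d_i}(o_i)\overline{\phi_{d_i'}(o_i)}\prod_{e\in F}|\lambda_e|^2,
$$

and $X$ is the product of these integrals and the remaining links.

Take $r=4m^2$. Step 1 and Hölder's inequality give

$$
\|X\|_r\le(Cm)^{C(1+g+D|\mathcal I|)}\,n^{-|\mathcal I|/2-(g_2-4)_+/16}.
$$

Independence of the observations, Lemma S4 and (S2) give $\|Y\|_2\le(Cm)^{Cm}$. Applying $|ab|\le|a|^2+|b|^2$ to the two products of weights gives

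$$
\|Y\|_1\le\varsigma^{-g-2D|\mathcal I|}\{\mathcal W(T)+\mathcal W(T')\}.
$$

By interpolation,

$$
|E(XY)|\le\|X\|_r\|Y\|_1^{1-2/r}\|Y\|_2^{2/r}\le C\|X\|_r(\|Y\|_1+e^{-r}).
$$

The last step follows by treating $\|Y\|_1\ge e^{-r}$ and $\|Y\|_1<e^{-r}$ separately.

*Step 4: summation.* We have $(Cm)^{CD}=n^{o(1)}$. By (S9), for any fixed $C_1$ and large $n$,

$$
|E(XY)|\le(Cm)^{C(1+m/D)}(2m)^{-C_1g}\{\mathcal W(T)+\mathcal W(T')+e^{-4m^2}\}.
$$

Given $T$ and $g$, there are at most $(2m)^{C_2(g+1)}$ choices of $T'$, for an absolute constant $C_2$. Indeed, $T'$ is obtained by deleting at most $g$ edges, adding at most $g$ edges and choosing a root. Take $C_1>C_2$ and use (S8). The quantity in the lemma is then at most

$$
(Cm)^{C(1+m/D)}\{\theta^m+(Cm)^{Cm}e^{-4m^2}\}.
$$

This is at most $C\theta^{m/2}$, because $\log(Cm)/D\to0$ uniformly in the stated range of $m$. ∎

### A.2 Proof of Theorem 1

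Take $v=\Theta_ke_j$, so that $v_j=v^T\Theta_k^{-1}v=(\Theta_k)_{jj}$. This number is bounded above and away from zero. The sum of $|v^T\Delta v|$ over $j$ is $O(n^{1/2})$. After decreasing $\eta$ in Lemma S2, the expression in braces in (S3) is therefore at most $v_j+\eta/2$ for most $j$.

Suppose that an estimator has maximal risk $R/n$ with $R$ bounded. We may truncate it to $[-K-1,K+1]$. Apply (S3) with $\sigma=B=(R/n)^{1/2}$, and average over $r\in[0,n^{-1/4}]$. This gives

$$
v_j-2Bn^{1/4}\le\{R(v_j+\eta/2)\}^{1/2}+o(1).
$$

Hence $R\ge v_j-\eta$ for large $n$.

For the second claim, put $d=(v_j/n)^{1/2}/6$. Suppose that $\operatorname{pr}(|\tilde\beta_j-\beta_j|\ge d)<1/3$ throughout $\mathcal N_\epsilon$. Let $\mathsf T=1\{\tilde\beta_j>\beta_j^0+3d/2\}$ and $r_0=3d/v_j$. Then $E\Phi(\beta+rv,q)$ increases by at least $1/3-o(1)$ between $r=0$ and $r=r_0$. But (S3), with $\sigma=1/2$ and $B=1$, bounds the increase by $(1+\eta/v_j)^{1/2}/4+o(1)$. This is a contradiction for small $\eta$. ∎

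### A.3 Proof of Theorem 2

The map $\zeta$ fixes $0$ and $1$. It sends the closed disc of radius $R_0=(1-e^{-1-1/\rho})/(1-e^{-1/\rho})>1$ into $\mathcal O$, since on that disc its real part lies in $[-\rho\log2,1+\rho]$ and its imaginary part in $[-\pi\rho/2,\pi\rho/2]$.

For $F$ holomorphic on $\mathcal O$, let $\mathcal S_NF$ be the sum of the Taylor coefficients of $F\circ\zeta$ up to order $N$. Cauchy's formula gives, in Euclidean or $L^2$ norm,

$$
\|\mathcal S_NF-F(1)\|\le CR_0^{-N}\sup_{\mathcal O}\|F\|.\tag{S10}
$$

By construction $E\widehat\beta_N=\mathcal S_N\xi$. The bias of $\widehat\beta$ is therefore smaller than every power of $n$.

Let $k_m(s)=n^{1/2}\sum_{T\in\mathcal T_m}\alpha^Th_T$. By (S6), the Hoeffding decomposition of $X_N=n^{1/2}\alpha^T(\widehat\beta_N-E\widehat\beta_N)$ is

$$
X_N=\sum_{m=1}^N\frac{n^m}{n(n-1)\cdots(n-m+1)}\cdot\frac{\mathbb U(\mathcal S_Nk_m)}{m!}.
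$$

The terms are orthogonal, and $\|\mathbb U(k)/m!\|_2^2\le\|k\|_2^2/m!$ for symmetric $k$. Lemma S5 and (S10) show that, for fixed $m_0$ and $m_0\le N\le\lceil\log^2n\rceil$,

$$
\Big\|X_N-\sum_{m\le m_0}\frac{\mathbb U\{k_m(1)\}}{m!}\Big\|_2\le Ce^{-cm_0}+o(1).\tag{S11}
$$

Fix $m$. By Step 1 of Lemma S5, a tree with a white vertex contributes $O(n^{-1/16})$ to $k_m$ in $L^2$, with one exception. The exception is a tree whose only white vertex is the root and has two children $i,l$. Its root link is

$$
n^{-1/2}x_i^TG\,E\{(\alpha^TGx)\phi_2xx^T\}\,Gx_l,
$$

which is an ordinary edge with a bounded matrix. So $k_m(1)$ is a finite sum of tree kernels, up to $o(1)$ in $L^2$. The same is true of $\mathcal S_{N_0}k_m$ for fixed $N_0$, because the Taylor coefficients of $\phi_d$ at $s=0$ are weights and those of the edge matrices are bounded.

*Part (i).* By Lemma S1(b) and the method of moments, the finite sum in (S11) is asymptotically normal. Its variance is bounded. It is also bounded below, by the term with $m=1$. To see this, differentiate $E\psi_t=0$ to get $E[\psi_t\{y-b'(u)\}]=w$, so that $E(\psi_t^2\mid x)\ge w^2/b''$. Letting $m_0\to\infty$ proves that $X_N/\operatorname{sd}(X_N)\to N(0,1)$ in distribution.

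Now fix $N_0$. A U-statistic is determined by the functional that it estimates. We may therefore compute $\widehat S$ by squaring the Hoeffding expansion of that functional around $P$. The terms involving its value at $P$ cancel in $\widehat\sigma^2$. Up to $o_P(1)$, what remains is the part of $X_{N_0}^2$ in which the two index sets overlap.

Kernels that are $o(1)$ in $L^2$ contribute $o_P(1)$ both to $X_{N_0}^2$ and to its disjoint part, so they may be dropped. By Lemma S1(b), the overlapping part then has mean $\operatorname{var}(X_{N_0})+o(1)$ and second moment $\operatorname{var}(X_{N_0})^2+o(1)$, since only one pairing of the four factors respects the overlaps. Hence $\widehat\sigma^2-\operatorname{var}(X_{N_0})\to0$ in probability.

All these bounds are uniform. Letting $N_0\to\infty$ sufficiently slowly and using (S11) proves (i).

*Part (ii).* Take $\alpha=e_j$, fix $m_0$, and work at the center. We bound $\sum_{m\le m_0}\|k_m(1)\|_2^2/m!$ in three parts.

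- By (S8), the diagonal terms from trees without white vertices sum to at most $\theta^2\Gamma_{jj}$.
- By Lemma S1(c), the absolute values of the cross terms between such trees sum over $j$ to $O(n^{1/2})$.
- For an exceptional tree, (S2) and (S7) bound the sum over $j$ of the squared norms by $Cn\operatorname{tr}M=O(n^{1/2})$.

For any $\eta>0$, the total is thus at most $\theta^2\Gamma_{jj}+\eta$ for most $j$. By continuity, for the same indices it is at most $\theta^2\Gamma_{jj}+2\eta$ throughout $\mathcal N_\epsilon$ when $\epsilon$ is small. Choosing $m_0$ large in (S11) and $\eta$ small proves (ii).

*Part (iii).* Take $\xi_0=\beta^0$, $\Lambda=0$ and $t(x)=\min(x^T\Gamma x/n,C)+\eta$, with $C$ large. Then $x^T\Gamma x\le nt(x)$ except with probability $e^{-n}$. Also $\Gamma\succeq\Theta_1\succeq cI$. By (2), $\xi_s=\beta^0$ for all $s$, and

$$
H_s=s^2J+(1-s)^2I,\qquad\Omega_s=s^4J,\qquad J=E\{xx^Tw(x^T\beta^0,t(x))\}.
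$$

Therefore $H_s^{-1}\Omega_sH_s^{-1}\preceq J^{-1}$. By continuity, $J^{-1}\preceq(1-\delta)\Gamma$ for small $\eta$ and large $n$. ∎

### A.4 Proof of Theorem 3

For fixed $t$, the definition of $\Theta(t)$ gives

$$
p/n=E\big[\{x^T\Theta(t)x/n\}\,w(x^T\beta^0,t)\big].
$$

By Assumption 4 and uniform integrability, $x^T\Theta(t)x/n\to\kappa/\bar w(t)$ in probability. By continuity and induction,

$$
\|\Theta_{k+1}-\Theta(t_k)\|\to0,\qquad t_0=0,\quad t_{k+1}=\kappa/\bar w(t_k).
$$

If $\kappa>\kappa^*$, this increasing recursion has no fixed point, so $t_k\to\infty$. Since $w(u,t)\le1/t$, we have $\Theta(t_k)\succeq t_k\Sigma^{-1}$. Theorem 1 with large $k$ proves (ii).

If $\kappa<\kappa^*$, then $t_k\uparrow t_-$, and Theorem 1 gives the lower bound in (i). For the upper bound, choose $t$ close to $t_+$ with $t\bar w(t)>\kappa$. Put $\Gamma=(1+\eta')\Theta(t)$, where $\eta'>0$ is small enough that $t'=(1+\eta')\kappa/\bar w(t)<t$. Then

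$$
\mathcal F(\Gamma)=\Theta(t')+o(1)\preceq\Theta(t)+o(1)I .
$$

So $\Gamma$ is a strict supersolution, and Theorem 2 applies. ∎

### A.5 Proof of Theorem 4

Let $\mu(z)=1/(1+e^{-z})$. Then $\tilde\psi_t(y,v)=y-\mu\{v+t(y-1/2)\}$. If $y\sim\operatorname{Bernoulli}\{\mu(u)\}$, the variable $z=u+t^{1/2}Z+t(y-1/2)$ has density

$$
e^{-t/8}\,\frac{\cosh(z/2)}{\cosh(u/2)}\,(2\pi t)^{-1/2}e^{-(z-u)^2/(2t)}.\tag{S12}
$$

Integrating $\mu'(z)=\operatorname{sech}^2(z/2)/4$ against this density gives (5).

We use Prékopa's (1973) theorem that marginals of log-concave functions are log-concave. It shows that $w(u,t)$ is even and log-concave in $u$, and hence decreases in $|u|$. It also shows that

$$
k(v)=E[\operatorname{sech}(U/2)\operatorname{sech}\{(U+v)/2\}]
$$

is even and log-concave, so $k(e^r)$ is log-concave in $r$. The variable $\log|Z|$ has a log-concave density. Hence $t\bar w_\gamma(t)=te^{-t/8}Ek(t^{1/2}|Z|)/4$ is strictly log-concave in $\log t$. This proves $t_-=t_+$. Together with (5), it also shows that $t_*$ and $\kappa^*$ are continuous in $\gamma$.

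*Lower bounds.* Apply Theorem 3 at $Q^0=N(0,I)$ and $\beta^0=\gamma'e_1$, with $\gamma'<\gamma$. A small neighborhood of this center lies in $\mathcal P(\gamma,\epsilon)$, and $\Theta(t)_{jj}=1/\bar w_{\gamma'}(t)$ for $j\ne1$. The members of the class with $\Sigma=I$ form a rotation invariant family, so a bound for one coordinate holds for every unit $\alpha$. Letting $\gamma'\uparrow\gamma$ proves (ii) and the converse in (i).

*Two inequalities.* Let $y\sim\operatorname{Bernoulli}\{\mu(u)\}$ and $z=u'+t^{1/2}Z+t(y-1/2)$, where $u'$ lies between $0$ and $u$. We claim that

$$
E\mu'(z)\ge w(u,t),\qquad E\{y-\mu(z)\}^2\le E\mu'(z).\tag{S13}
$$

By symmetry, assume $0\le u'\le u$. The law of $y$ is a mixture of $\operatorname{Bernoulli}\{\mu(u')\}$ and the point mass at one. In the first component, $z$ has density (S12) with $u'$ in place of $u$. In the second, $z\sim N(u'+t/2,t)$.

Both densities are at least as large at $z>0$ as at $-z$. Hence $\partial E\mu'(z)/\partial u'=E\mu''(z)\le0$. Equality holds in the first claim at $u'=u$, so that claim follows.

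For the second claim, the left side minus the right side vanishes in the first component, by (2). In the second component it equals $-E\{\mu(-z)\tanh(z/2)\}$. This is nonpositive, because the ratio of the densities at $z>0$ and $-z$ is at least $e^z=\mu(z)/\mu(-z)$.

*Verification of Assumption 3.* Fix $t$ slightly above $t_*$, so that $\bar w=\bar w_\gamma(t)$ satisfies $\kappa<t\bar w<1$. Take $\xi_0=0$ and $t(x)=t$. Consider any center with $Q^0=N(0,\Sigma)$ and $\beta^T\Sigma\beta\le\gamma^2$, and write $u=x^T\beta$. In the bounds on the sandwich matrix $H_s^{-1}\Omega_sH_s^{-1}$ below, the constants do not depend on $\Lambda$.

The case $s=0$ is trivial, since $\Omega_0=0$. For $s>0$, put $\lambda=(1-s)/s$ and $\ell=\Lambda\lambda$. Equation (3) becomes

$$
E\{x\psi_t(y,x^T\xi)\}=(\ell\Sigma+\lambda^2I)\xi .
$$

Without the term $\lambda^2I$, the solution is $c_s\beta$, because $E(x\mid u)$ is proportional to $u\Sigma\beta$. The scalar $c_s$ solves

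$$
E\{u\psi_t(y,c_su)\}=\ell c_sEu^2,\tag{S14}
$$

and lies in $[0,1]$ by (2). If $\beta=0$, take $c_s=0$. Since $|\psi_t|\le1$, we have $\|c_s\beta\|\le C/\ell$ for $s<1$. Strong convexity then gives $\|\xi_s-c_s\beta\|\le C\lambda^2/\ell^2=C/\Lambda^2$. At $s=1$ the two vectors are equal.

Suppose that $\lambda\ge1$, so that $\ell\ge\Lambda$. Then

$$
\frac{H_s}{s^2\ell}=\Sigma+\frac{\lambda^2}\ell I+O(\Lambda^{-1}),\qquad\frac{\Omega_s}{s^4\ell^2}=t\Sigma+O(\Lambda^{-1}).
$$

The sandwich matrix is therefore at most $t\Sigma^{-1}+O(\Lambda^{-1})I$, and $t<1/\bar w$.

Suppose that $\lambda\le1$. Normalize $H_s$ by $s^2(1+\ell)$ and $\Omega_s$ by its square. Dropping $\lambda^2I$ and replacing $\xi_s$ by $c_s\beta$ then changes the sandwich matrix by $O(\Lambda^{-1})$. Put

$$
v=c_su+t^{1/2}Z,\qquad\bar h=-E\tilde\psi_t'(y,v),\qquad\bar a=E\tilde\psi_t(y,v)^2 .
$$

By (S13), $\bar a\le\bar h$ and $\bar h\ge\bar w$. After whitening by $\Sigma$, the simplified matrices $H_s/s^2$ and $\Omega_s/s^4$ act on the orthogonal complement of $\Sigma^{1/2}\beta$ as the scalars $\bar h+\ell$ and $E(\tilde\psi_t-\ell v)^2$.

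Gaussian integration by parts and (S14) give $E(v\tilde\psi_t)=\ell c_s^2Eu^2-t\bar h$. Therefore

$$
E(\tilde\psi_t-\ell v)^2=\bar a+2\ell t\bar h+\ell^2t-\ell^2c_s^2Eu^2\le(\bar h+\ell)^2/\bar w .
$$

In the remaining direction the sandwich matrix is bounded. Let $\Pi$ be the orthogonal projection onto the span of $\beta$. In all cases we have shown that

$$
H_s^{-1}\Omega_sH_s^{-1}\preceq\Sigma^{-1}/\bar w+C\Pi+O(\Lambda^{-1})I .
$$

Take $\Gamma=(1+\eta')(\Sigma^{-1}/\bar w+C\Pi)$ with $(1+\eta')\kappa<t\bar w$, and then take $\Lambda$ large. Chi-square concentration gives $x^T\Gamma x\le nt$ outside an event of exponentially small probability. Assumption 3 thus holds at every Gaussian center, with the same tuning and the same constants. Theorem 2 then applies on the union of their neighborhoods, which contains $\mathcal P(\gamma,\epsilon)$.

Finally, $\sum_j\Pi_{jj}\le1$, and $1/\bar w_\gamma(t)\to t_*/\kappa$ as $t\downarrow t_*$. Taking $t-t_*$ and $\eta'$ small gives the stated variance bound. ∎
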